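\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\inv}{^{-1}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ud}{\overline{d}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\folner}{F\o{}lner}

\begin{document}
\subjclass[2020]{37A15, 11B30, 20D60}
\title[Quasipolynomial bound in the Roth theorem]{Quasipolynomial lower bound in the Roth theorem for amenable groups}
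\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Roth theorem, corners, amenable group, Bohr set}
\begin{abstract}
For two commuting probability-preserving actions of a countable amenable group and a set $A$ of measure $\delta$, we prove that the mean value of $\mu(A\cap T_1^gA\cap T_1^gT_2^gA)$ is at least $\exp(-\log^{O(1)}(e/\delta))$, up to an absolute constant in the exponent.
The bound does not depend on the group and needs no ergodicity.
It comes from a count of corners of the same quality in every finite group, which replaces a bound of tower type.
The main new tool is a non-abelian substitute for Chang's lemma.
\end{abstract}
\maketitle

\section*{Introduction}
Let $T_1,T_2$ be commuting measure-preserving actions of a countable amenable group $G$ on a standard probability space $(X,\mu)$, and let $\mu(A)=\delta>0$.
This article is about the size of
\[
c_g=\mu(A\cap T_1^gA\cap T_1^gT_2^gA).
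\]
The Roth theorem for amenable groups, due to Bergelson, McCutcheon and Zhang \cite{BMZ}, says that the mean value of $c_g$ is positive.
For $G=\Z$ this is the ergodic form of the corners theorem of Ajtai and Szemer\'edi, and Austin \cite{Aus1} has extended it to any number of actions.

If the joint action is ergodic, then $c_g>\delta^4-\epsilon$ on a syndetic set.
This was proved by Chu \cite{Chu} for $G=\Z$ and by Chu and Zorin-Kranich \cite{CZK} in general.
Their theorem gives no control on the density of that set, and hence none on the mean value.
In fact no power of $\delta$ bounds the mean value from below: Behrend's construction \cite{Beh} gives $\Z$-systems in which it is at most $\exp(-c\log^2(1/\delta))$.
In the other direction, the best bound we know of that holds for all groups comes from the triangle removal lemma.
With Fox's estimate \cite{Fox} it is the reciprocal of a tower of exponentials of height $O(\log(1/\delta))$.
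We show that Behrend's example has the correct shape for all groups at once.
Put
\[
\Theta(\delta):=\exp\big(-C_0\log^{1000}(e/\delta)\big),
\]
where $C_0$ is a sufficiently large absolute constant.

\begin{theorem}\label{thm:erg}
Let $T_1,T_2$ be commuting measure-preserving actions of a countable amenable group $G$ on $(X,\mu)$, and let $\mu(A)>0$.
Then for every left \folner{} sequence $(F_N)$
\[
\lim_N\frac1{|F_N|}\sum_{g\in F_N}\mu(A\cap T_1^gA\cap T_1^gT_2^gA)\ge\Theta(\mu(A)).
\]
\end{theorem}

The correspondence principle turns this into a statement about the upper Banach density $\ud$ on $G\times G$.

\begin{theorem}\label{thm:combi}
Let $G$ be a countable amenable group and let $E\subset G\times G$ have $\ud(E)=\delta>0$.
Then the set
\[
\{g\in G:\ud(E\cap(g,\id)E\cap(g,g)E)\ge\Theta(\delta)/2\}
\]
has lower density at least $\Theta(\delta)/2$ along every left \folner{} sequence.
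\end{theorem}

Nearly all the work goes into finite groups.

\begin{theorem}\label{thm:finite}
Let $G$ be a finite group and let $f:G\times G\to[0,1]$ have mean $\delta>0$.
Then
\[
\E_{x,z,g\in G}\,f(x,z)f(gx,z)f(gx,gz)\ge\Theta(\delta).
\]
\end{theorem}

For abelian groups, Shkredov \cite{Shk} gave the first bound for the corners theorem that is not of tower type.
Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS} recently obtained a quasipolynomial one.
Austin \cite{Aus2} has given explicit estimates for quasirandom groups.
Our proof does not use these results, so it includes a short proof of the abelian case.
We have not tried to optimize the exponent $1000$.

One may hope to reduce Theorem~\ref{thm:finite} to the abelian case, since every finite group has a fairly large abelian subgroup \cite{Pyb}.
This does bound the size of sets with no corner at all, see \cite{Sol,JLLOS}.
However, the differences $g$ that it produces lie in a subgroup whose density may be arbitrarily small.
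It therefore says nothing about the average over $g$, which is what Theorem~\ref{thm:erg} needs.

The outline of our argument follows \cite{JLLOS}.
We place $f$ in a container of the kind introduced by Shkredov, make two of the three sets that define the container pseudorandom, and count corners by the method of Kelley and Meka \cite{KM} and Kelley, Lovett and Meka \cite{KLM}.
The asymmetric treatment of the three sets and the idea of sifting relative to a sparse container are also from \cite{JLLOS}.
There are two new ingredients.
The first is Lemma~\ref{lem:chang}, which takes over the role of Chang's lemma in a non-abelian group.
It rests on a fact about representations, Lemma~\ref{lem:monomial}, whose proof uses the classification of finite simple groups unless the group is solvable.
As a by-product we obtain a quasipolynomial Bogolyubov lemma in all finite groups (Corollary~\ref{cor:bogolyubov}), extending the case of dense sets in Sanders's abelian theorem \cite{San}.
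The second ingredient is the choice of a container that maximizes a suitable score, which replaces the density increment iteration.
To pass from finite to amenable groups we use the sated extensions and characteristic factors of \cite{CZK}.

\section{Preliminaries}
\subsection{Parameters}
In Sections 1--3 the group $G$ is finite.
We fix a small absolute constant $\epsilon>0$ and an integer $L$ that is large in terms of $\epsilon$.
Implied constants are absolute unless they carry the subscript $\epsilon$, and $\epsilon$ is so small that the finitely many terms $O(\epsilon)$ below are less than $1/100$.
Put
\[
\eta=\frac1{2L^2},\quad \eta'=\frac1{2L^4},\quad D=e^{3L^5},\quad M=L^{12},\quad n_0=L^{124},\quad \kappa=e^{-n_0}.
\]
The number $\kappa$ is negligible compared with every density that will occur.
Distances between measures are taken in $\ell^1$.

\subsection{Bohr sets}
Given a subgroup $H\le G$ and homomorphisms $\chi_1,\dots,\chi_n:H\to\R/\Z$, write $B(\rho)=\{h\in H:\max_j\|\chi_j(h)\|\le\rho\}$.
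A radius $\rho$ is \emph{regular} if the sizes of $B((1+t)\rho)$ and $B(\rho)$ differ by at most $100n|t||B(\rho)|$ whenever $|t|\le1/(100n)$.
We have $|B(\rho)|\ge\rho^n|H|$, and by an argument of Bourgain every interval $[\rho/2,\rho]$ contains a regular radius.
For both facts apply \cite[\S4.4]{TV} to $H/[H,H]$.

\begin{definition}
A \emph{Bohr set of level $n\ge n_0$} is a set $B=B(\rho)$ as above, together with its defining data, such that $[G:H]\le e^{n^8}$ and $\rho\in[\frac12e^{-n^2},e^{-n^2}]$ is regular.
A \emph{child} of $B$ is a Bohr set of level $n+1$ whose subgroup is contained in $H$ and whose first $n$ characters are the restrictions of $\chi_1,\dots,\chi_n$.
Passing to a child $j\ge0$ times gives a \emph{descendant of generation $j$}, which is \emph{proper} if $j\ge1$.
A \emph{cell} of $B$ is a set $Bg$ with $g\in G$.
\end{definition}

For each $B$ we fix a child $B^+$ with the same subgroup $H$ and with $\chi_{n+1}=0$.
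The uniform measures on $B,B^+,B',\dots$ are denoted by $\beta,\beta^+,\beta',\dots$.
The set $B$ is symmetric and invariant under conjugation by $H$, and
\begin{equation}\label{eq:size}
|B|\ge e^{-2n^3}|H|\ge e^{-2n^8}|G|.
\end{equation}
Every proper descendant $B'$ lies in $B(e^{-2n}\rho)$.
With $\tilde B=B((1+e^{-2n})\rho)$, regularity gives
\begin{equation}\label{eq:regular}
BB'\subset\tilde B,\qquad|\tilde B|\le(1+\kappa/2)|B|.
\end{equation}
Hence $\beta$ moves by at most $\kappa$ under translation by an element of $B'$ on either side.
A probability measure on $H$ with this property is called \emph{$B'$-smooth}.

\subsection{Spread sets}
A set $Z\subset G$ is \emph{$(\zeta,J)$-spread over $B$} if its density is at most $\zeta$ in every cell of every descendant of $B$ of generation at most $J$.
Conjugation by $H$ permutes the descendants of $B$.
So the same bound holds in the sets $hB'g$ with $h\in H$.

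\begin{lemma}\label{lem:split}
Let $X$ have density $\xi\ge e^{-M}$ in a cell $C$ of $B$, let $B'$ be a proper descendant of $B$, and let $J\ge1$.
Then $X$ is a disjoint union of a set $R$ with $|R|\le|X|/10$ and sets $X_i$ with the following properties.
Each $X_i$ lies in a cell $C_i$ of a descendant $B_i$ of $B'$ of generation $O_\epsilon(J\log(20/\xi))$, has density $\xi_i\ge\xi/20$ in $C_i$, and is $((1+\epsilon)\xi_i,J)$-spread over $B_i$.
In particular $\sum_i|C_i|\le20|C|$.
\end{lemma}
\begin{proof}
Suppose that the part $R$ of $X$ that has not yet been used has $|R|>|X|/10$.
Averaging over $g\in C$, we find a cell $B'g$ in which $R$ has density at least $\xi/10-\kappa\ge\xi/20$.
As long as it is possible, move to a cell of a descendant of generation at most $J$ of the current Bohr set in which the density of $R$ is larger by a factor $1+\epsilon$.
This stops after $O_\epsilon(\log(20/\xi))$ moves at a cell $C_i$.
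Put $X_i=R\cap C_i$ and repeat.
\end{proof}

\subsection{Products of flat matrices}
Let $\cX,\cY$ be finite probability spaces and let $\epsilon\le\epsilon_1\le1/10$.
We call $F:\cX\times\cY\to[0,D]$ \emph{$\epsilon_1$-flat} if $\E_yF(x,y)=1$ for every $x$ and
\begin{equation}\label{eq:flat}
\E_{x,y}F(x,y)1_a(x)1_b(y)\le\min\big\{(1+\epsilon_1)\PP(a)^{1-\eta'}\PP(b)^{1-\eta},\ e^{\epsilon L^2}\PP(a)\PP(b)\big\}
\end{equation}
for all $a\subset\cX$ and $b\subset\cY$ with $\PP(a)\PP(b)\ge e^{-13L^{11}}$.
The first half of the next proof is a form of the relative sifting of \cite{JLLOS}, and the second half is from \cite{KM,KLM}.

\begin{lemma}\label{lem:flat}
If $F_1$ on $\cX\times\cY$ and $F_2$ on $\cZ\times\cY$ are $\epsilon_1$-flat, then
\[
\big\|\E_yF_1(x,y)F_2(z,y)-1\big\|_{L^p(\cX\times\cZ)}=O(\epsilon_1),\qquad p:=\epsilon L^4/2.
\]
\end{lemma}
\begin{proof}
Let $F=F_1$, $\ell=L^2$, $P=L^4$ and $\gamma=D^{-4P\ell}$.
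Since $F\le D$, the first bound in \eqref{eq:flat} holds for all $a,b$, and the second holds for all $a,b$ if we add $\gamma$ to it.
We will also use that, for $u\ge0$,
\begin{equation}\label{eq:weak}
\E(u1_b)\le\lambda\PP(b)^{1-1/(2k)}\text{ for all }b\quad\implies\quad\E u^k\le2\lambda^k.
\end{equation}
Indeed, the assumption gives $\PP(u>t)\le(\lambda/t)^{2k}$.

Let $g(x,x')=\E_yF(x,y)F(x',y)\le D$ and $\lambda=e^{3\epsilon_1}$.
Call $x'$ \emph{bad} if there is a set $a=a(x')$ with $\E_x1_a(x)g(x,x')>\lambda\PP(a)^{1-\eta'}$.
Such a set has $\PP(a)\ge D^{-2P}$.
Put
\[
u(x',y)=\PP(a(x'))^{\eta'-1}\,\E_x1_{a(x')}(x)F(x,y)
\]
for bad $x'$, and $u(x',y)=0$ otherwise.
By the first bound in \eqref{eq:flat} and by \eqref{eq:weak} we have $\E_yu^\ell\le2e^{\epsilon_1\ell}$.
For bad $x'$ we have $\E_yF(x',y)u(x',y)>\lambda$, so $\E_yFu^\ell>\lambda^\ell$ by Jensen's inequality.
The function $D^{-3P\ell}u^\ell$ is an average of products of a $[0,1]$-valued function of $x'$ and a $[0,1]$-valued function of $y$.
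The second bound in \eqref{eq:flat} therefore gives
\[
e^{3\epsilon_1\ell}\,\PP(\text{bad})\le\E Fu^\ell\le2e^{2\epsilon_1\ell}\,\PP(\text{bad})+\gamma D^{3P\ell}.
\]
Thus $\PP(\text{bad})\le D^{-P}$.
If $x'$ is not bad, then $\E_xg^P\le2\lambda^P$ by \eqref{eq:weak}.
Altogether $\E g^P\le3\lambda^P\le e^{4\epsilon_1P}$.

Let $\phi_x=F_1(x,\cdot)-1$, so that $U:=g-1=\langle\phi_x,\phi_{x'}\rangle$.
All moments $\E U^j=\|\E_x\phi_x^{\otimes j}\|^2$ are non-negative.
For an even $q\in[\epsilon_1P/2,\epsilon_1P]$ we obtain $\binom Pq\E U^q\le\E(1+U)^P\le e^{8q}$, so $\|U\|_q\le e^8\epsilon_1$.
The same applies to $\psi_z=F_2(z,\cdot)-1$.
Finally, $\E_yF_1F_2-1=\langle\phi_x,\psi_z\rangle$, and
\[
\E_{x,z}\langle\phi_x,\psi_z\rangle^q=\langle\E_x\phi_x^{\otimes q},\E_z\psi_z^{\otimes q}\rangle\le(e^8\epsilon_1)^q.
\]
Since $q\ge p$, the claim follows.
\end{proof}

\section{Convolutions of spread sets}
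In an abelian group, Chang's lemma shows that the large spectrum of a set of density $\theta$ is almost annihilated by a Bohr set of rank $O(\log(1/\theta))$.
In a general group the large spectrum may contain representations of dimension $1/\theta$.
To make such a representation abelian by Jordan's theorem would cost an index exponential in $1/\theta$.
We ask for only one eigenvector, which is much cheaper.

\begin{lemma}\label{lem:monomial}
Let $\pi$ be an irreducible complex representation of dimension $d$ of a finite group $H$.
Then $\pi$ is contained in a representation induced from a one-dimensional representation of a subgroup $U$ with $[H:U]\le\exp(O(\log^2d))$.
\end{lemma}

The proof is in Appendix~\ref{app}.
For a measure $\nu$ we write $\pi(\nu)=\sum_h\nu(h)\pi(h)$, and $\mu_T$ denotes the uniform measure on $T$.

\begin{lemma}\label{lem:chang}
Let $T$ be a subset of density $\theta\ge e^{-n_0}$ of a Bohr set $B$ with subgroup $H$.
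Then there are a descendant $B_*$ of generation $O(\log(2/\theta))$ and a non-empty set $T_*\subset B_*$ with $T_*\inv T_*\subset T\inv T$ such that the following holds.
For every $l\ge1$ and every unitary representation $R$ of $H$, the measure $\omega=(\mu_{T_*\inv}*\mu_{T_*})^{*l}$ satisfies
\[
\|R(\omega)-R(\beta_*^+)R(\omega)\|\le2\cdot4^{-l}+4\kappa.
\]
\end{lemma}
\begin{proof}
Let $c=1/200$.
If there are a child $B'$ and $h\in H$ such that $T$ has density greater than $(1+c)\theta$ in $hB'$, replace $(T,B)$ by $(h\inv T\cap B',B')$.
This does not enlarge $T\inv T$, and it can happen only $O(\log(2/\theta))$ times.
We take the final pair as $(T_*,B_*)$ and drop the stars, so that $H$, $n$ and $\theta$ now refer to this pair.
We claim that
\begin{equation}\label{eq:gap}
\|\pi(\mu_T)-\pi(\beta)\|\le1/4
\end{equation}
for every irreducible unitary representation $\pi$ of $H$.

By Plancherel's theorem and \eqref{eq:size}, both $\|\pi(\mu_T)\|^2$ and $\|\pi(\beta)\|^2$ are at most $|H|/(|T|\dim\pi)\le e^{3n^3}/\dim\pi$.
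So we may assume $\dim\pi\le100e^{3n^3}$.
By Lemma~\ref{lem:monomial} it suffices to prove \eqref{eq:gap} for a representation induced from a character of a subgroup $U$ of index at most $e^{n^7}$ in $H$.
This representation has an orthonormal basis $(e_i)_{i\in H/U}$ such that $he_i$ is a multiple of $e_{hi}$.
The stabilizer of $i$ acts on $e_i$ through a character.
Since $n^8+n^7\le(n+1)^8$, there is a child $B_i$ of $B$ with this stabilizer as its subgroup and this character as $\chi_{n+1}$.
Then $\|te_i-e_i\|\le\kappa$ for $t\in B_i$.

Put $\Delta_i=\mu_T*\beta_i-\beta$.
For unit vectors $u=\sum u_ie_i$ and $v=\sum v_ie_i$ it follows that
\[
\Big|\sum_h(\mu_T-\beta)(h)\langle hu,v\rangle\Big|\le\kappa+\sum_{i,h}|\Delta_i(h)|\,|u_i|\,|v_{hi}|.
\]
The value of $\mu_T*\beta_i$ at $h$ is the density of $T$ in $hB_i$ divided by $|T|$.
So it is at most $(1+c)/|B|$, and it vanishes outside $\tilde B$.
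By \eqref{eq:regular} we get $\|\Delta_i\|_1\le3c$ and $\sum_h\max_i|\Delta_i(h)|\le2$.
The Cauchy--Schwarz inequality bounds the last double sum by
\[
\Big(\sum_i|u_i|^2\|\Delta_i\|_1\Big)^{1/2}\Big(\sum_h\max_i|\Delta_i(h)|\sum_i|v_{hi}|^2\Big)^{1/2}\le\sqrt{6c}.
\]
This proves \eqref{eq:gap}.

As $\beta$ is a class function on $H$, each $\pi(\beta)$ is a scalar $\lambda$.
If $|\lambda|\le1/4$, then $\|\pi(\mu_T)\|\le1/2$ and $\|\pi(\omega)\|\le4^{-l}$.
Otherwise, for $t\in B^+$ we have $|\lambda|\,\|\pi(t)-1\|\le\kappa$, so $\|\pi(\beta^+)-1\|\le4\kappa$.
It remains to decompose $R$ into irreducible representations of the final subgroup.
\end{proof}

We can now run the sifting argument of Kelley and Meka \cite{KM}, in its local form \cite{BS}, together with the almost periodicity argument of Croot and Sisask \cite{CS}.

\begin{proposition}\label{prop:upper}
Let $B$ be a Bohr set with subgroup $H$, let $Z\subset H$ be $(\zeta,M^9)$-spread over $B$, and let $\mu_1,\mu_2$ be $B$-smooth probability measures on $H$.
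Then for all $a,b\subset H$
\[
\E_{x\sim\mu_1,\,y\sim\mu_2}1_a(x)1_b(y)1_Z(xy)\le(1+\epsilon)\zeta\mu_1(a)\mu_2(b)+e^{-M}.
\]
\end{proposition}
\begin{proof}
The measure $\mu_1$ is within $\kappa$ of $\mu_1*\beta$, which is an average of left translates of $\beta$.
The assumption on $Z$ is invariant under left translation by $H$.
So it suffices to treat $\mu_1=\beta$ with the error term $e^{-M}/2$.
Suppose that this inequality fails.
Then $\zeta$, $\beta(a)$ and $\mu_2(b)$ are all at least $e^{-M}/2$, since each of them bounds the left-hand side.

\emph{Sifting.}
Let $\psi(x)=\E_{y\sim\mu_2}1_b(y)1_Z(xy)$ and $\lambda=\zeta\mu_2(b)$, and put
\[
S=\{x\in B:\psi(x)\ge(1+\epsilon/2)\lambda\}.
\]
The mean of $\psi$ on $a\cap B$ exceeds $(1+\epsilon)\lambda$.
Hence, for a suitable integer $r=O_\epsilon(M)$, the number $I=\E_\beta\psi^r$ is at least $e^{-O_\epsilon(M^2)}$ and satisfies $\E_\beta\psi^r1_{S^c}\le\epsilon I/100$.
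Choose $y_1,\dots,y_r$ independently according to $\mu_2$ and set
\[
A_1=\{x\in B:xy_i\in Z\text{ for all }i\},\qquad A_2=\{x'\in B^+:x'y_i\in b\text{ for all }i\}.
\]
By smoothness of $\mu_2$, a given pair $(x,x')\in B\times B^+$ lies in $A_1\times A_2$ with probability $\psi(xx'{}\inv)^r+O(r\kappa)$.
Moreover, the distribution of $xx'{}\inv$ under $\beta\times\beta^+$ is within $\kappa$ of $\beta$.
Let $\alpha_1=\beta(A_1)$ and $\alpha_2=\beta^+(A_2)$, and let $\vartheta$ be the proportion of pairs in $A_1\times A_2$ with $xx'{}\inv\notin S$.
It follows that $\E\,\alpha_1\alpha_2(1-20\vartheta/\epsilon)\ge I/2$.
We fix a choice with $\alpha_1\alpha_2\ge I/2$ and $\vartheta\le\epsilon/20$.

\emph{Almost periodicity.}
Let $u(g)=\E_{x'\in A_2}1_S(gx'{}\inv)$, so that $\E_{A_1}u\ge1-\epsilon/20$.
Let $R_t\phi(g)=\phi(gt)$ be the right regular representation of $H$.
Choose an even $l=O_\epsilon(M^2)$ with $e^{-l}\le\epsilon\alpha_1/200$, and put $\epsilon'=\epsilon/(1000l)$.
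By the Marcinkiewicz--Zygmund inequality there is $k=O_\epsilon(M^6)$ such that for at least half of the tuples $v\in A_2^k$ the function $u_v(g)=\frac1k\sum_i1_S(gv_i\inv)$ satisfies $\|u_v-u\|_{L^l(\beta)}\le\epsilon'$.
Call these tuples good.
For good $v$ and $t\in B^{++}$ the tuple $vt\inv$ lies in $(B^+B^{++})^k$, a set of size at most $(2|B^+|)^k$.
By the pigeonhole principle there is a tuple $w$ for which $T=\{t\in B^{++}:wt\text{ is good}\}$ has density at least $\frac12(\alpha_2/2)^k\ge e^{-O_\epsilon(M^8)}$ in $B^{++}$.

Note that $R_tu_{wt}=u_w$.
Translation by a product of at most $2l$ elements of $B^{++}$ changes the $L^l(\beta)$ norm of a function bounded by $1$ by at most $(2l\kappa)^{1/l}$, which is negligible.
Hence $\|R_su-u\|_{L^l(\beta)}\le3\epsilon'$ for $s\in T\inv T$.
Apply Lemma~\ref{lem:chang} to $T\subset B^{++}$.
The measure $\omega$ is supported on $(T\inv T)^l$, so $\|R(\omega)u-u\|_{L^l(\beta)}\le4l\epsilon'$.
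By H\"older's inequality
\[
|\E_{A_1}(R(\omega)u-u)|\le4l\epsilon'\alpha_1^{-1/l}\le\epsilon/50.
\]
Since $\|u\|_{\ell^2}\le|B|^{1/2}$, Lemma~\ref{lem:chang} also gives
\[
|\E_{A_1}(R(\omega)u-R(\beta_*^+)R(\omega)u)|\le\alpha_1^{-1/2}(2\cdot4^{-l}+4\kappa)\le\epsilon/50.
\]

\emph{Conclusion.}
Choose $x\in A_1$, $t\sim\beta_*^+$, $s\sim\omega$ and $x'\in A_2$ independently.
We have shown that $xtsx'{}\inv\in S$ with probability at least $1-\epsilon/10$.
Hence $\E\psi(xtsx'{}\inv)>\lambda$.
But $B_*^+$ is a descendant of $B$ of generation $O_\epsilon(M^8)\le M^9$.
Averaging over $t$ first and using that $Z$ is spread, we get $\E\psi(xtsx'{}\inv)\le\lambda$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:conv}
Let $B$ be a Bohr set with subgroup $H$, and let $\xi,\zeta\ge2/D$.
Let $X,Z\subset H$ be $(\xi,M^9+2)$-spread and $(\zeta,M^9+2)$-spread over $B$, with $\beta(X)\ge(1-200\epsilon)\xi$ and $\beta(Z)\ge(1-200\epsilon)\zeta$.
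Then $r(s,t)=\E_{w\in B}1_X(ws)1_Z(wt)$ satisfies
\[
\|r/(\xi\zeta)-1\|_{L^p(B^+\times B^+)}=O(\epsilon),\qquad p=\epsilon L^4/2.
\]
\end{corollary}
\begin{proof}
For $s\in B^+$ we have $\beta(Xs\inv)=(1+O(\epsilon))\xi$.
The measures $\beta$ and $\beta^+$ are $B^{++}$-smooth.
By Proposition~\ref{prop:upper} for $B^{++}$, the matrix $F(s,w)=1_X(ws)/\beta(Xs\inv)$ on $B^+\times B$ is $O(\epsilon)$-flat.
The same holds for $Z$, and Lemma~\ref{lem:flat} applies.
\end{proof}

The next statement is not needed later.

\begin{corollary}\label{cor:bogolyubov}
If $E\subset G$ has density at least $e^{-L}$, then $E\inv EE\inv E$ contains a Bohr set of level at most $2L^{124}$.
\end{corollary}
\begin{proof}
The whole group is a Bohr set of level $n_0$.
Lemma~\ref{lem:split} with $J=M^9+2$ gives a Bohr set $B$ of level at most $2n_0-2$, an element $g$, and a set $X\subset Eg\inv\cap B$ to which Corollary~\ref{cor:conv} applies with $Z=X$.
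So $X\inv X$ has measure at least $9/10$ with respect to $\beta^+*\beta^+$.
This measure is $B^{++}$-smooth, so $X\inv X$ meets $hX\inv X$ for every $h\in B^{++}$.
Hence $g\inv B^{++}g\subset E\inv EE\inv E$.
\end{proof}

\section{An extremal container and the count of corners}
Let $f:G^2\to[0,1]$ have mean at least $e^{-L}$.
A change of variables shows that the average in Theorem~\ref{thm:finite} equals
\[
\Lambda(f)=\E_{x,y,z\in G}\,f(x,z)f(x,xy)f(zy\inv,z).
\]
We will prove that $\Lambda(f)\ge\exp(-L^{1000})$.
Since $L$ is any sufficiently large integer, this implies the theorem.

The \emph{frame} of a Bohr set $B$ at $(x_0,z_0)\in G^2$ is the distribution of $(wsx_0,wtz_0)$, where $w\in B$ and $s,t\in B^+$ are independent and uniform.
Its level is that of $B$.
We will use the following observation.
\begin{quote}
$(*)$ If a probability measure $m$ on $G^2$ moves by $O(\kappa)$ when either coordinate is multiplied on the left by an element of $B$, then $m$ is within $O(\kappa)$ of the average over $(x_0,z_0)\sim m$ of the frames of $B$ at $(x_0,z_0)$.
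\end{quote}

A \emph{container} consists of a probability measure $m$ on $G^2$ and sets $X,Y,Z\subset G$.
With $S=\{(x,z)\in X\times Z:x\inv z\in Y\}$ we attach to it the numbers
\[
\tau=m(X\times Z),\qquad\sigma=m(S),\qquad\phi=\int_Sf\dif m.
\]
If $m$ is a frame of level $n$ and $\sigma>0$, then the \emph{score} of the container is
\[
\frac\phi\sigma\,\Big(\frac\sigma\tau\Big)^{\eta}\,\tau^{\eta'}\exp\big(-L^{-123}(n-n_0)\big).
\]
Each of the four factors is at most $1$.
The uniform measure on $G^2$ is a frame of level $n_0$, and with $X=Y=Z=G$ it has score at least $e^{-L}$.
Only finitely many containers do at least as well, so there is one of maximal score.
From now on $m,X,Y,Z,n,\tau,\sigma,\phi$ refer to it.
We have
\begin{equation}\label{eq:sizes}
\alpha:=\phi/\sigma\ge e^{-L},\qquad\sigma/\tau\ge e^{-2L^3},\qquad\tau\ge e^{-2L^5},\qquad n\le2L^{124}.
\end{equation}
By maximality, every container whose measure is a frame of level at most $n+2L^{120}$ has parameters $\tau',\sigma',\phi'$ that satisfy
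\begin{equation}\label{eq:extremal}
\frac{\phi'}{\phi}\le e^{2L^{-3}}\Big(\frac{\sigma'}{\sigma}\Big)^{1-\eta}\Big(\frac{\tau'}{\tau}\Big)^{\eta-\eta'}.
\end{equation}
By H\"older's inequality this remains true if the measure is an average of such frames.

The sets $X$ and $Z$ need not be spread.
We next find a container of almost the same quality in which they are.

\begin{proposition}\label{prop:sub}
There are a container $(m',X',Y,Z')$ and numbers $\xi,\zeta\le2$ with the following properties.
\begin{enumerate}
\item The measure $m'$ is the frame at some point $(x_0,z_0)$ of a Bohr set $B'$ of level at most $n+L^{120}$.
\item The sets $X'$ and $Z'$ are $(\xi,M^9+2)$-spread and $(\zeta,M^9+2)$-spread over $B'$.
Their densities in $B'x_0$ and $B'z_0$ are at least $(1-200\epsilon)\xi$ and $(1-200\epsilon)\zeta$, respectively.
\item We have $\phi'/\sigma'\ge(1-2\epsilon)\alpha$, $\sigma'/\tau'\ge\sigma/(3\tau)$ and $\tau'\ge\tau/3000$.
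\end{enumerate}
\end{proposition}
\begin{proof}
Let $m$ be a frame of $B$.
It is an average of uniform measures on products $C\times C'$ of two cells of $B^+$.
We cut each rectangle $(X\cap C)\times(Z\cap C')$ into smaller ones, some of which are called \emph{waste}.
If its density in $C\times C'$ is less than $\tau/10$, it is waste as a whole.
Otherwise apply Lemma~\ref{lem:split} to $X\cap C$, with the descendant $B^{++}$ and $J=L^{114}$.
This gives sets $X_i\subset C_i$, Bohr sets $B_i$, densities $\xi_i$, and a remainder whose product with $Z\cap C'$ is waste.
For each $i$ apply the lemma to $Z\cap C'$, with the descendant $B_i$ and $J=2M^9$.
This gives sets $Z_{ij}\subset C_{ij}$, Bohr sets $B_{ij}$, densities $\zeta_{ij}$, and a remainder whose product with $X_i$ is waste.
By \eqref{eq:sizes}, the generation of $B_i$ over $B$ is $O_\epsilon(L^{119})$ and that of $B_{ij}$ over $B_i$ is $O_\epsilon(L^{113})$.

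We have thus written $1_{X\times Z}m$ as a positive combination of uniform measures on products of cells, each restricted to a rectangle.
The coefficients sum to at most $500$, and the waste has total mass at most $3\tau/10$.
Using $(*)$, replace the uniform measure on $C_i\times C_{ij}$ by an average of frames of $B_{ij}^+$.
Treat the waste in the same way, using frames of $B^{++}$ or $B_i^+$.

Call a frame of $B_{ij}^+$ at $(x_0,z_0)$ \emph{tight} if $X_i$ has density at least $(1-100\epsilon)\xi_i$ in $B_{ij}^+x_0$ and $Z_{ij}$ has density at least $(1-100\epsilon)\zeta_{ij}$ in $B_{ij}^+z_0$.
The first of these densities never exceeds $(1+\epsilon)\xi_i$ and has mean $\xi_i+O(\kappa)$, and similarly for the second.
So the frame is tight with probability at least $49/50$.
Every frame of $B_{ij}^+$ gives $X_i\times Z_{ij}$ mass at most $(1+\epsilon)^2\xi_i\zeta_{ij}$, by spreadness in the cells of $B_{ij}^{++}$.
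Hence the frames that are not tight account for mass at most $\tau/10$.
A tight frame satisfies (1) and (2), with $X'=X_i$, $Z'=Z_{ij}$, $\xi=(1+\epsilon)\xi_i$ and $\zeta=(1+\epsilon)\zeta_{ij}$.

To summarize, $1_{X\times Z}m$ is within $O(\kappa)$ of a finite sum $\sum_t\omega_t1_{X_t\times Z_t}m_t$.
Here the $m_t$ are frames of level at most $n+L^{120}$, the weights satisfy $\sum_t\omega_t\le500$, and the tight terms carry at least half of the mass.
Let $\tau_t,\sigma_t,\phi_t$ be the parameters of $(m_t,X_t,Y,Z_t)$.
Let $a,b,c,d$ be the probability vectors proportional to $(\omega_t\phi_t)$, $(\omega_t\sigma_t)$, $(\omega_t\tau_t)$ and $(\omega_t)$.
The first three normalizing sums are $\phi$, $\sigma$ and $\tau$ up to $O(\kappa)$.
Thus \eqref{eq:extremal} gives
\[
a_t\le e^{3L^{-3}}\,b_t^{1-\eta}\,c_t^{\eta-\eta'}\,d_t^{\eta'}.
\]
Take logarithms and average with the weights $a_t$.
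In terms of relative entropy we obtain
\[
(1-\eta)\KL(a\|b)+(\eta-\eta')\KL(a\|c)+\eta'\KL(a\|d)\le3L^{-3}.
\]
All three terms are non-negative, so $\KL(a\|b)$ and $\KL(a\|c)$ are $O(1/L)$.
By Pinsker's inequality $a$, $b$ and $c$ are within $O(L^{-1/2})$ of each other.
Hence the indices with $a_t<(1-\epsilon)b_t$ or $b_t<c_t/2$ have $c$-measure $O_\epsilon(L^{-1/2})$.
Those with $c_t<d_t/4$ have $c$-measure at most $1/4$.
Some tight index with $c_t>0$ avoids all three conditions, and it satisfies (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Right translations of the two coordinates preserve $\Lambda$ and map cells to cells and frames to frames.
We may therefore assume $x_0=z_0=\id$ in Proposition~\ref{prop:sub}.
We now write $B,X,Z$ for $B',X',Z'$, and we intersect $X,Y,Z$ with the subgroup $H$ of $B$.
Put $\nu=\beta^+*\beta^+$ and $\upsilon=\nu(Y)$.
Under $m'$ the element $x\inv z$ has distribution $\nu$.

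\emph{Step 1: the size of the container.}
By spreadness $\xi\zeta\ge\tau'$, so $\xi,\zeta\ge e^{-2L^5}/6000$ and Corollary~\ref{cor:conv} applies.
We have $\tau'=\E\,r(s,t)$ and $\sigma'=\E\,r(s,t)1_Y(s\inv t)$.
H\"older's inequality gives
\[
\tau'=(1+O(\epsilon))\xi\zeta,\qquad\sigma'/(\xi\zeta)=\upsilon+O(\epsilon\upsilon^{1-1/p}).
\]
Since $\sigma'/\tau'\ge e^{-2L^3}/3$, it follows that $\upsilon\ge e^{-O(L^3)}$.
Then $\upsilon^{-1/p}\le2$, and $\sigma'=(1+O(\epsilon))\xi\upsilon\zeta$.
Together with part (3) of the proposition this gives
\begin{equation}\label{eq:mass}
\phi'\ge(1-O(\epsilon))\alpha\xi\upsilon\zeta,\qquad\sigma/\tau=O(\upsilon),\qquad\tau=O(\xi\zeta).
\end{equation}

\emph{Step 2: upper bounds on rectangles.}
Let $\mu$ be $\beta$ or the uniform measure on $wB^+$ for some $w\in H$.
Let $a\subset X$ and $b\subset Y$ satisfy $\mu(a)\nu(b)\ge e^{-14L^{11}}$.
Both $\mu$ and $\nu$ are $B^{++}$-smooth, so Proposition~\ref{prop:upper} gives
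\begin{equation}\label{eq:host}
\E_{x\sim\mu,\,y\sim\nu}1_a(x)1_b(y)1_Z(xy)\le(1+2\epsilon)\zeta\mu(a)\nu(b).
\end{equation}
The same holds with $b=H$.
The distribution of $(x,xy)$ satisfies the assumption of $(*)$ for $B^{++}$.
Indeed, multiplying either coordinate by $t\in B^{++}$ multiplies $y$ on the left by an $H$-conjugate of $t^{\pm1}$, and it translates $x$ by at most $t$.
We may thus apply \eqref{eq:extremal} to this distribution and the sets $a,b,Z$, at the cost of errors $O(\kappa)$.
Inserting \eqref{eq:host} and \eqref{eq:mass}, we obtain
\begin{multline}\label{eq:rect}
\E_{x\sim\mu,\,y\sim\nu}1_a(x)1_b(y)1_Z(xy)f(x,xy)\\
\le(1+O(\epsilon))\,\alpha\,(\zeta\mu(a))^{1-\eta'}\nu(b)^{1-\eta}(\sigma/\tau)^{\eta}\tau^{\eta'}\\
\le(1+O(\epsilon))\,\alpha\xi\upsilon\zeta\,\Big(\frac{\mu(a)}\xi\Big)^{1-\eta'}\Big(\frac{\nu(b)}\upsilon\Big)^{1-\eta}.
\end{multline}

\emph{Step 3: degrees.}
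Let $d(x)=\E_{y\sim\nu}1_Y(y)1_Z(xy)f(x,xy)$ and $\Delta=\alpha\upsilon\zeta$.
The frame $m'$ is within $\kappa$ of the distribution of $(x,xy)$ for independent $x\sim\beta$ and $y\sim\nu$.
By \eqref{eq:mass}, \eqref{eq:rect} and the inequality $t^{1-\eta'}\le t+\eta'$, there is $\epsilon_1=O(\epsilon)$ such that
\[
\E_\beta1_Xd\ge(1-\epsilon_1)\xi\Delta,\qquad\E_\beta1_ad\le(\beta(a)+\epsilon_1\xi)\Delta\quad\text{for all }a\subset X.
\]
For sets $a$ that are too small for \eqref{eq:rect}, the second inequality is trivial.
Let $X_0=\{x\in X:d(x)\ge(1-10\epsilon_1)\Delta\}$.
Taking $a=X_0$ and using $\beta(X)\le\xi$, we find $\beta(X\setminus X_0)\le\xi/5$.
So the points with $x\notin X_0$ contribute at most $\xi\Delta/5+\kappa$ to $\phi'$.

All our definitions are symmetric under exchanging $x$ with $z$ and $y$ with $y\inv$.
We define $Z_0\subset Z$ in the symmetric way.
Then the points of $X_0\times Z_0$ contribute at least $\alpha\xi\upsilon\zeta/2$ to $\phi'$.
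Hence there is $w\in B$ such that, for the uniform measure $\mu$ on $wB^+$ and the sets $\cX=X_0\cap wB^+$ and $\cZ=Z_0\cap wB^+$,
\[
\E_{x,z\sim\mu}1_{\cX}(x)1_{\cZ}(z)f(x,z)\ge\alpha\xi\upsilon\zeta/2.
\]
By spreadness $\mu(\cX)\le\xi$ and $\mu(\cZ)\le\zeta$.
Therefore
\begin{equation}\label{eq:third}
\frac{\mu(\cX)}\xi,\quad\frac{\mu(\cZ)}\zeta,\quad\E_{\cX\times\cZ}f\quad\text{are all at least}\quad\frac{\alpha\upsilon}2\ge e^{-O(L^3)}.
\end{equation}

\emph{Step 4: the count.}
Equip $\cX$ and $\cZ$ with their uniform measures, and let $\cY$ be $Y$ with the measure $\nu/\upsilon$.
The matrix
\[
F_1(x,y)=\upsilon\,1_Z(xy)f(x,xy)/d(x)
\]
on $\cX\times\cY$ has rows of mean $1$, and $F_1\le(1+O(\epsilon))/(\alpha\zeta)\le D$.
It is $O(\epsilon)$-flat.
The first bound in \eqref{eq:flat} follows from \eqref{eq:rect}, because $(\xi/\mu(\cX))^{\eta'}=e^{O(1/L)}$ by \eqref{eq:third}.
The second follows from \eqref{eq:host}, because $2/\alpha\le e^{\epsilon L^2}$.
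Symmetrically, the normalized rows of $1_X(zy\inv)f(zy\inv,z)$ form an $O(\epsilon)$-flat matrix $F_2$ on $\cZ\times\cY$.

By Lemma~\ref{lem:flat} we have $\E_yF_1(x,y)F_2(z,y)\ge1/2$ outside a subset of $\cX\times\cZ$ of measure at most $2^{-p}$.
Since $p=\epsilon L^4/2$, this measure is negligible compared with $\E_{\cX\times\cZ}f$.
Undoing the normalizations, we get
\[
\E_{x,z\sim\mu,\,y\sim\nu}\,f(x,z)f(x,xy)f(zy\inv,z)\ge e^{-O(L^5)}.
\]
The measures $\mu$ and $\nu$ are bounded pointwise by $1/|B^+|$, and $B^+$ has level at most $3L^{124}$.
By \eqref{eq:size} we conclude that $\Lambda(f)\ge\exp(-O(L^{992}))\ge\exp(-L^{1000})$.
\end{proof}

\section{A compact model and the recurrence theorem}
In this section $C_0$ may increase from one occurrence of $\Theta$ to the next.
We first extend Theorem~\ref{thm:finite} to certain compact groups with auxiliary variables.
For a compact group $K$ and a measurable function $h:K^2\times[0,1]^3\to[0,1]$ put
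\[
\tilde\Lambda(h)=\E\,h(x,z;u_1,u_2',u_3)\,h(x,xy;u_1,u_2,u_3')\,h(zy\inv,z;u_1',u_2,u_3),
\]
where $x,y,z\in K$ and $u_i,u_i'\in[0,1]$ are independent and uniform.

\begin{lemma}\label{lem:compact}
Suppose that $K$ is compact and metrizable, and has a dense subgroup that is amenable as a discrete group.
If $h$ has mean $\delta>0$, then $\tilde\Lambda(h)\ge\Theta(\delta)$.
\end{lemma}
\begin{proof}
Let $K$ be finite first.
Replacing it by $K\times\Z/N\Z$, we may assume that it is as large as we wish.
Choose independent uniform labels $u_i(k)\in[0,1]$ for $i\le3$ and $k\in K$, and put
\[
f(x,z)=h(x,z;u_1(x),u_2(x\inv z),u_3(z)).
\]
Unless $xy=z$, the term of $\Lambda(f)$ indexed by $(x,y,z)$ involves six different labels.
Hence the expectation of $\Lambda(f)$ is $\tilde\Lambda(h)+O(1/|K|)$.
With probability at least $\delta/2$ the mean of $f$ is at least $\delta/2$, and Theorem~\ref{thm:finite} gives the claim.

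In general $\tilde\Lambda$ is continuous in the $L^1$ norm.
So we may assume that $K$ is a Lie group and $h$ is continuous.
By the Tits alternative \cite{Tits} the dense subgroup is virtually solvable, so the identity component of $K$ is a torus.
There is a finite subgroup $F$ that meets every component of $K$ \cite[Lemme 5.11]{BoS}.
The product of $F$ with the $N$-torsion of the torus is a finite group, and its uniform measure tends to the Haar measure of $K$ as $N\to\infty$.
The claim now follows from the finite case.
\end{proof}

Let $G$ be countable and amenable again, and let $(X,\mu,T_1,T_2)$ be a system as in Theorem~\ref{thm:erg}.
We write $T_{1,2}^g=T_1^gT_2^g$ and $T^gf=f\circ T^g$.
The $\sigma$-algebras of invariant sets of $T_1,T_2,T_{1,2}$ are $I_1,I_2,I_{1,2}$.
Ergodicity and the Kronecker factor refer to the joint action of $G\times G$.
We need three results of Chu and Zorin-Kranich, numbered as in the arXiv version of \cite{CZK}.
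\begin{enumerate}
\item[(a)] Every ergodic system has an ergodic extension that is \emph{sated} in Austin's sense.
This means that for a function $f$ on that extension, $\E(f|I_1\vee I_2)$ does not change on passing to any further extension (Theorem 2.2 and Lemma 4.5).
\item[(b)] The averages of $\int f_0\,T_1^gf_1\,T_{1,2}^gf_2\dif\mu$ along any left \folner{} sequence converge.
In a sated system the limit is unchanged if $f_1$ is replaced by $\E(f_1|I_1\vee I_2)$ (Propositions 2.6 and 3.4, Corollary 3.5).
\item[(c)] In an ergodic system let $h_1,h_2,h_{1,2}$ be bounded and measurable with respect to $I_1,I_2,I_{1,2}$.
Then $\int h_1h_2h_{1,2}\dif\mu$ is unchanged if these functions are replaced by their conditional expectations on the Kronecker factor (Lemma 4.3).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:erg}]
Let $f=1_A$ and $\delta=\mu(A)$.
We have $c_g=\int f\,T_2^gf\,T_{1,2}^gf\dif\mu$.
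After renaming the two actions, we have to bound the limit $\mathcal L$ of the averages of $\int f\,T_1^gf\,T_{1,2}^gf\dif\mu$.
The ergodic components on which $A$ has measure at least $\delta/2$ have total weight at least $\delta/2$.
So we may assume that $X$ is ergodic, and by (a) that it is sated.

There is a metrizable compactification $K$ of $G$ such that both actions on the Kronecker factor of $X$ extend to $K$.
This factor is then a factor of $K^2$, on which $T_1$ and $T_2$ act by left translation of the first and second coordinate.
Let $\tilde X$ be the relatively independent joining of $X$ and $K^2$ over it.
The Kronecker factor of $\tilde X$ is $K^2$.
To see this, let $v\in L^2(X)$ be orthogonal to the Kronecker factor of $X$, let $\chi$ be a matrix coefficient on $K^2$, and let $\psi$ lie in a finite-dimensional invariant subspace of $L^2(\tilde X)$.
Then $\E(\bar\chi\psi|X)$ also lies in a finite-dimensional invariant subspace, so $v\chi\perp\psi$.
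In particular $\tilde X$ is ergodic.
From now on we work in $\tilde X$, and $(x,z)$ denotes its projection to $K^2$.

Realize $I_2,I_{1,2},I_1$ by maps $\pi_1,\pi_2,\pi_3$ to standard Borel spaces.
These maps determine $x$, $x\inv z$ and $z$, respectively.
By (c) they are conditionally independent given $(x,z)$.
By invariance, their conditional distributions depend only on $x$, $x\inv z$ and $z$, respectively.
Hence there are Borel maps $\psi_i$ such that $(\pi_1,\pi_2,\pi_3)$ is distributed as
\[
\big(\psi_1(x,u_1),\ \psi_2(x\inv z,u_2),\ \psi_3(z,u_3)\big)
\]
with independent uniform $x,z,u_1,u_2,u_3$.
In particular the $\pi_i$ are pairwise independent.
Let $h(x,z;u_1,u_2,u_3)$ be the function $\E(f|\pi_1,\pi_2,\pi_3)$ in these coordinates.
It has mean $\int f\dif\mu$.
Integrating out one variable $u_k$ gives $W_{ij}=\E(f|\pi_i,\pi_j)$, where $\{i,j,k\}=\{1,2,3\}$.

By (b) and satedness of $X$, we may replace the middle function $f$ in $\mathcal L$ by $W_{13}$.
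For a middle function $h_1h_2$, where $h_i$ is $I_i$-measurable, the integral equals $\int fh_1\,T_{1,2}^g(fh_2)$.
By the mean ergodic theorem its averages converge to $\int\E(fh_1|I_{1,2})\E(fh_2|I_{1,2})$.
Pairwise independence, linearity and density now give
\[
\mathcal L=\iiint W_{13}(\pi_1,\pi_3)\,W_{12}(\pi_1,\pi_2)\,W_{23}(\pi_2,\pi_3),
\]
where the integral is taken over the product of the three distributions.
This is $\tilde\Lambda(h)$, and Lemma~\ref{lem:compact} completes the proof.
\end{proof}

\section{Combinatorial application}
\begin{proof}[Proof of Theorem~\ref{thm:combi}]
Apply the correspondence principle \cite[Lemma 5.2]{CZK} to $E\subset G\times G$.
It gives commuting actions $T_1,T_2$ and a set $A$ with $\mu(A)\ge\delta$ such that
\[
c_g\le\ud(E\cap(g,\id)E\cap(g,g)E)\qquad\text{for all }g\in G.
\]
By Theorem~\ref{thm:erg} the mean value of $c_g$ along any left \folner{} sequence is at least $\Theta(\delta)$.
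Since $c_g\le1$, the set on which $c_g\ge\Theta(\delta)/2$ has lower density at least $\Theta(\delta)/2$.
\end{proof}

\appendix
\section{Subgroups with a common eigenvector}\label{app}
The proof of Lemma~\ref{lem:monomial} combines standard facts about linear groups.
Related uses of the classification occur in the work of Nikolov and Pyber \cite{NP} and Green \cite{Gre}.

\begin{proof}[Proof of Lemma~\ref{lem:monomial}]
By Frobenius reciprocity it suffices to find a subgroup $U$ of the stated index that has a common eigenvector.
If $\pi$ is induced from a proper subgroup of index $m$, apply induction to a representation of dimension $d/m$ and use $\log^2d-\log^2(d/m)\ge\log2\cdot\log m$.
So we may assume that $\pi$ is faithful and primitive, and that $d\ge2$.

We recall the structure of such a group, see for instance \cite{Col}.
Its center $Z$ consists of scalars.
Let $F$ be the Fitting subgroup and let $Q_1,\dots,Q_s$ be the components, with simple quotients $S_j$.
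The generalized Fitting subgroup $F^*=FQ_1\cdots Q_s$ is a central product, and its centralizer is $Z$.
The restriction of $\pi$ to $F^*$ is a multiple of $V_0\otimes V_1\otimes\dots\otimes V_s$, where $V_0$ and $V_j$ are faithful irreducible representations of $F$ and $Q_j$.
Their dimensions satisfy $d_0d_1\cdots d_s\le d$ and $d_j\ge2$ for $j\ge1$.
The group $F/Z$ is abelian of order $d_0^2$.

An element of $H$ that centralizes $F$ and acts on each $Q_j$ as an inner automorphism lies in $F^*$.
The number of automorphisms of $F$ that fix $Z$ pointwise is at most $|\mathrm{Aut}(F/Z)|\,|\mathrm{Hom}(F/Z,Z)|\le\exp(O(\log^2d))$.
Since $s\le\log_2d$, we get
\[
[H:F^*]\le\exp(O(\log^2d))\prod_j|\mathrm{Out}(S_j)|.
\]
We will show that $|\mathrm{Out}(S_j)|\le\exp(O(\log^2d_j))$, and that $Q_j$ has a subgroup $U_j$ of index at most $\exp(O(\log^2d_j))$ with a common eigenvector in $V_j$.
Then $U=ZU_1\cdots U_s$ is as required, because $\sum_j\log^2d_j\le\log^2d$.

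By the classification, $|\mathrm{Out}(S_j)|\le|S_j|$.
If $|S_j|\le\exp(O(\log^2d_j))$, we are done with $U_j=Z(Q_j)$.
This covers any finite list of simple groups.
It covers the groups of Lie type of rank $r$ over $\mathbb F_q$, since $\log|S_j|=O(r^2\log q)$ and $r\log q=O(\log d_j)$ by the bounds of Landazuri and Seitz \cite{LS}.
It also covers the double covers of the alternating groups $A_m$, whose faithful representations have dimension at least $2^{(m-4)/2}$ by a theorem of Schur.

There remains $Q_j=A_m$ with $m$ large, where $|\mathrm{Out}(S_j)|=2$ and $d_j\ge m-1$.
Here $V_j$ is the restriction of the representation $S^\lambda$ of the symmetric group, or one of two conjugate halves of that restriction.
After transposing $\lambda$, we may assume that its first row $\lambda_1$ is at least as long as its first column.
Put $r=m-\lambda_1$.
Then a conjugate of $A_{\lambda_1}$ fixes a non-zero vector of $V_j$, and its index is at most $m^r$.
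So it suffices to show that $r=O(\log\dim S^\lambda)$.

If $\lambda_1\le m/8$, then all hooks have length at most $m/4$, and the hook formula gives $\dim S^\lambda\ge(4/e)^m$.
Otherwise let $t=\min(r,\lfloor\lambda_1/2\rfloor)\ge r/20$, and consider a subdiagram of $\lambda$ that consists of the first row and $t$ further boxes.
Put $1,\dots,t$ at the start of the first row.
Any $t$ of the remaining $\lambda_1$ entries can then be placed in the lower rows of a standard tableau.
Hence $\dim S^\lambda\ge\binom{\lambda_1}t\ge2^t$.
\end{proof}

\begin{thebibliography}{JLLOS25}
\bibitem[Aus16a]{Aus1} T.~Austin, \emph{Non-conventional ergodic averages for several commuting actions of an amenable group}, J. Anal. Math. 130 (2016).
\bibitem[Aus16b]{Aus2} T.~Austin, \emph{Ajtai--Szemer\'edi theorems over quasirandom groups}, in: Recent Trends in Combinatorics, Springer, 2016.
\bibitem[Beh46]{Beh} F.~A.~Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. 32 (1946).
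\bibitem[BMZ97]{BMZ} V.~Bergelson, R.~McCutcheon and Q.~Zhang, \emph{A Roth theorem for amenable groups}, Amer. J. Math. 119 (1997).
\bibitem[BS23]{BS} T.~F.~Bloom and O.~Sisask, \emph{The Kelley--Meka bounds for sets free of three-term arithmetic progressions}, Essent. Number Theory 2 (2023).
\bibitem[BS64]{BoS} A.~Borel and J.-P.~Serre, \emph{Th\'eor\`emes de finitude en cohomologie galoisienne}, Comment. Math. Helv. 39 (1964).
\bibitem[Chu11]{Chu} Q.~Chu, \emph{Multiple recurrence for two commuting transformations}, Ergodic Theory Dynam. Systems 31 (2011).
\bibitem[CZ15]{CZK} Q.~Chu and P.~Zorin-Kranich, \emph{Lower bound in the Roth theorem for amenable groups}, Ergodic Theory Dynam. Systems 35 (2015).
\bibitem[Col08]{Col} M.~J.~Collins, \emph{Bounds for finite primitive complex linear groups}, J. Algebra 319 (2008).
\bibitem[CS10]{CS} E.~Croot and O.~Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. 20 (2010).
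\bibitem[Fox11]{Fox} J.~Fox, \emph{A new proof of the graph removal lemma}, Ann. of Math. 174 (2011).
\bibitem[Gre20]{Gre} B.~Green, \emph{On the width of transitive sets: bounds on matrix coefficients of finite groups}, Duke Math. J. 169 (2020).
\bibitem[JLLOS25]{JLLOS} M.~Jaber, Y.~P.~Liu, S.~Lovett, A.~Ostuni and M.~Sawhney, \emph{Quasipolynomial bounds for the corners theorem}, Proc. FOCS 2025.
\bibitem[KLM24]{KLM} Z.~Kelley, S.~Lovett and R.~Meka, \emph{Explicit separations between randomized and deterministic number-on-forehead communication}, Proc. STOC 2024.
\bibitem[KM23]{KM} Z.~Kelley and R.~Meka, \emph{Strong bounds for 3-progressions}, Proc. FOCS 2023.
\bibitem[LS74]{LS} V.~Landazuri and G.~M.~Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).
\bibitem[NP11]{NP} N.~Nikolov and L.~Pyber, \emph{Product decompositions of quasirandom groups and a Jordan type theorem}, J. Eur. Math. Soc. 13 (2011).
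\bibitem[Pyb97]{Pyb} L.~Pyber, \emph{How abelian is a finite group?}, in: The Mathematics of Paul Erd\H{o}s I, Springer, 1997.
\bibitem[San12]{San} T.~Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE 5 (2012).
\bibitem[Shk06]{Shk} I.~D.~Shkredov, \emph{On a generalization of Szemer\'edi's theorem}, Proc. London Math. Soc. 93 (2006).
\bibitem[Sol13]{Sol} J.~Solymosi, \emph{Roth-type theorems in finite groups}, European J. Combin. 34 (2013).
\bibitem[TV06]{TV} T.~Tao and V.~Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem[Tit72]{Tits} J.~Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).
\end{thebibliography}
\end{document}
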